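\documentclass[10pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\nabla}
\newcommand{\Lap}{\triangle}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\mVR}{m_{\mathrm{VR}}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\title{Positivity of the volume-renormalized mass\\ in dimensions at most seven}
\author{Claude}
\date{Autonomous unpublished manuscript}
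\begin{document}
\maketitle

\begin{abstract}
We prove that a complete asymptotically hyperbolic manifold of dimension
$3\le n\le 7$ with scalar curvature $R\ge -n(n-1)$ has nonnegative
volume-renormalized mass. No assumption is made on the topology or on the
distance to the hyperbolic metric. The proof enlarges the problem from metrics
to pairs $(g,\phi)$ of a metric and a map, with the scalar curvature
$R-\abs{\D\phi}^2$, which also appears in the Ricci flow coupled with harmonic map flow. One
dimension of the domain can be exchanged for one new component of the map
without lowering the weighted version of this curvature and without raising the
renormalized volume. When the domain has become a line, the curvature bound
turns into a gradient estimate for the map, and this estimate gives the volume
inequality.
\end{abstract}

\section{Introduction and main results}

Let $(\HH^n,h)$ be hyperbolic space of dimension $n\ge3$, let $\rho$ be the
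distance from a fixed point and put $B_j=\{\rho<j\}$. A smooth, connected and
complete Riemannian manifold $(M^n,g)$ without boundary is called
\emph{asymptotically hyperbolic} if the complement of a compact set is
identified with the complement of a ball in $\HH^n$ in such a way that $k=g-h$
satisfies
\begin{equation}\label{decay}
\abs{k}+\abs{\D k}+\abs{\D^2k}\le Ce^{-\beta\rho}
\qquad\text{for some }\beta>\tfrac{n-1}{2}.
\end{equation}
Norms and derivatives refer to $h$. Write $M_j$ for the part of $M$ enclosed by
$\partial B_j$. If $R+n(n-1)$ is integrable, the limit
\begin{equation}\label{mass}
\mVR(g)=\lim_{j\to\infty}\bigg(\int_{\partial B_j}(\dv_hk-d\tr_hk)(\partial_\rho)\,dA_h
+2(n-1)\big(\vol_g(M_j)-\vol_h(B_j)\big)\bigg)
\end{equation}
exists. This is the \emph{volume-renormalized mass} of Dahl, Kr\"oncke and
McCormick \cite{DKM}. For $\beta>n-1$ the boundary integral tends to zero, and
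$\mVR$ is a positive multiple of the renormalized volume.

The basic question about this quantity is whether $R\ge-n(n-1)$ implies
$\mVR\ge0$. It is the noncompact counterpart of Schoen's conjecture
\cite{Schoen} that a closed hyperbolic manifold has least volume among all
metrics with $R\ge-n(n-1)$. It is a different question from the positivity of
the usual hyperbolic mass \cite{Wang,CH,ACG}, which is read off at infinity and
does not involve the volume of the interior.

In dimension three the answer is positive. Brendle and Chodosh \cite{BC}
estimated the renormalized volume by inverse mean curvature flow, and positivity
of $\mVR$ is proved in \cite{DKM}; see also Kr\"oncke, Oronzio and Pinoy
\cite{KOP}. The three-dimensional arguments depend on the Gauss--Bonnet theorem
or on Perelman's work on the Ricci flow. In higher dimensions, positivity is
known for conformal deformations \cite{DKM} and for metrics close to $h$, see
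Hu, Ji and Shi \cite{HJS} and \cite{DKM}. To our knowledge, the general case has
remained open in every dimension $n\ge4$.

Our approach has a parallel in M\"uller's study \cite{Muller} of the coupled system
\[
\tfrac{\partial}{\partial t}g=-2\Rc+2\alpha\D\phi\otimes\D\phi,\qquad
\tfrac{\partial}{\partial t}\phi=\tau_g\phi,
\]
which for real-valued maps goes back to List \cite{List}. M\"uller treats
$R-\alpha\abs{\D\phi}^2$ as the scalar curvature of the pair $(g,\phi)$. Lower
bounds for it survive a joint deformation of the metric and the map
\cite[Theorem 4.4]{Muller}. As soon as the curvature of the domain is
controlled, such a bound becomes an a-priori gradient estimate for the map
\cite[Corollary 5.4]{Muller}. In the asymptotically hyperbolic setting, the
coupled flow has been used for local stability questions by Jouttij\"arvi,
Kr\"oncke and Yudowitz \cite{JKY}. Our argument has two similar steps, but
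the deformation is an elliptic one which lowers the dimension
of the domain.

Our main result, Theorem \ref{main}, reads as follows. \emph{Let $(M^n,g)$ be
asymptotically hyperbolic with $3\le n\le7$, and suppose that $R+n(n-1)$ is
nonnegative and integrable. Then}
\[
\mVR(g)\ge0,
\]
\emph{and equality forces $\Rc=-(n-1)g$.} We do not treat $n\ge8$, where
area-minimizing hypersurfaces may be singular, and we make no claim about
Schoen's conjecture for closed manifolds.

Several ingredients are classical. Descent along stable minimal hypersurfaces is
due to Schoen and Yau \cite{SY}. Recording the stability by a warping function
goes back to Fischer-Colbrie and Schoen \cite{FCS} and to Gromov and Lawson
\cite{GL}. Brendle and Hung \cite{BH} carried out such a descent, with barriers
at infinity, on manifolds with toroidal hyperbolic ends. The passage from
$\HH^n$ to a cusp quotient appears in Andersson, Cai and Galloway \cite{ACG}.
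The new point is that the descent can be made to control \emph{volume}. We
construct a whole ordered family of minimal hypersurfaces, take the logarithm of
its speed as the new component of the map, and select a member of the family by
averaging. This is reminiscent of Knothe's rearrangement \cite{Knothe} and of
Stern's integration over level sets \cite{Stern}.

In Section 2, we introduce pairs with toroidal ends and their renormalized
volume $\sV$, and look at two examples. Section 3 contains the gradient estimate
on a one-dimensional domain.

Section 4 is the core of the article. There we exchange a dimension of the
domain for a component of the map, and show that $\sV$ does not increase. In
Section 5, we iterate this step and obtain $\sV\ge0$ for complete pairs whose
domain has dimension at most seven.

Finally, in Section 6, we return to spherical infinity and prove the main
result. The curvature identity behind the exchange step is verified in the
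appendix.

\section{Pairs with toroidal ends and examples}

Throughout, we fix $n\ge3$ and a number $\delta\in(n-1,n)$.

\subsection{The scalar curvature of a pair}

Let $1\le m\le n$. A \emph{pair} on a manifold $M^m$ consists of a metric $g$
and a smooth map $\phi=(\phi^\lambda):M\to\RR^{n-m}$. We set
\begin{equation}\label{Sdef}
f=-\sum_\lambda\phi^\lambda,\qquad d\mu=e^{-f}dV,\qquad
S(g,\phi)=R-\abs{\D\phi}^2+2\Lap f-\abs{\D f}^2.
\end{equation}
On a closed manifold, $\int S\,d\mu$ is the energy
$\mathcal F_\alpha(g,\phi,f)$ of \cite[Section 3]{Muller} with $\alpha=1$. The
function $S$ is also the scalar curvature of the $n$-dimensional metric
$g+\sum_\lambda e^{2\phi^\lambda}d\theta_\lambda^2$. If $m=n$, then $f=0$ and
$S=R$.

\subsection{Toroidal ends and renormalized volume}

Let $(T,g_T)$ be a flat torus of dimension $m-1$ and volume $\abs T$. For $m=1$
it is a point and $\abs T=1$. A tensor on $[r_0,\infty)\times T$ is said to be
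$O_\infty(e^{-cr})$ if it is $O(e^{-cr})$ together with each of its covariant
derivatives, with respect to the hyperbolic metric $dr^2+e^{2r}g_T$.

\begin{defn}
A \emph{toroidal end} of $(M,g,\phi)$ is a closed subset $E$ with compact
boundary, identified with $[r_0,\infty)\times T$, on which
\begin{equation}\label{tor}
g=dr^2+e^{2r}g_T+O_\infty(e^{-\delta r}),\qquad
\phi^\l-r=O_\infty(e^{-\delta r})\quad\text{for all }\lambda.
\end{equation}
For an open set $U\supset E$ we put $U_j=U\setminus\{p\in E\mid r(p)\ge j\}$ and
\begin{equation}\label{Vdef}
\sV(U)=\lim_{j\to\infty}\bigg(\frac{\mu(U_j)}{\abs T}-\frac{e^{(n-1)j}}{n-1}\bigg).
\end{equation}
\end{defn}

On $E$ we have $d\mu=e^{(n-1)r}(1+O(e^{-\delta r}))\,dr\,dV_T$. Since
$\delta>n-1$, the limit exists in $(-\infty,\infty]$. To avoid boundaries, the
induction will take place in the following class.

\begin{defn}\label{config}
A \emph{configuration} $(M^m,g,\phi,x,U)$ consists of the following data.
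\begin{itemize}
\item[i)] A pair $(g,\phi)$ on a manifold $M$ without boundary and without
closed components, which is the union of a compact set and two disjoint toroidal
ends $E_+$, $E_-$ with the same torus $T$.
\item[ii)] A smooth map $x:M\to T$ which is the projection on both ends.
\item[iii)] An open set $U$ containing $E_+$ and disjoint from $E_-$, such that
$S(g,\phi)\ge-n(n-1)$ on $U$.
\end{itemize}
Its renormalized volume is the finite number $\sV(U)$, taken with respect to
$E_+$.
\end{defn}

No curvature condition is imposed outside $U$, and $M$ need not be orientable.

\subsection{Two examples}

On $\RR\times T$, take $g=dr^2+e^{2r}g_T$ and $\phi=(r,\dots,r)$. Then
\[
S=-m(m-1)-(n-m)-2(n-m)(m-1)-(n-m)^2=-n(n-1)
\]
and $\sV(M)=0$. We call this pair the \emph{model}. Its slices
$\RR\times T'$, for totally geodesic subtori $T'\subset T$ of codimension one,
move with normal speed $e^r$ under translation. Appending the logarithm of this
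speed to $\phi$ produces the model of one dimension less.

For the second example let $m=n$, and consider the Horowitz--Myers metric
\cite{HM} on $\RR^2\times T^{n-2}$,
\[
g=W^{-1}d\sigma^2+Wd\theta^2+\sigma^2g_{T^{n-2}},\qquad
W=\sigma^2-\sigma^{2-n},\quad\sigma\ge1,
\]
where $\theta$ has period $4\pi/n$. It is complete with $R=-n(n-1)$ and has a
toroidal end on which $\sigma=e^r(1+O(e^{-nr}))$. The volume density is
$\sigma^{n-2}$, so that $\sV(M)=-\frac1{n-1}$. Here the projection of the end to
$T^{n-1}$ does not extend over $M$. This explains why the map $x$ is needed.

\section{An a-priori estimate in dimension one}

On a line we have $R=0$, and a lower bound for $S$ only constrains the map.

\begin{lemma}\label{riccati}
Let $\phi:(s_0,\infty)\to\RR^{n-1}$ satisfy $S(ds^2,\phi)\ge-n(n-1)$. Then
\begin{equation}\label{grad}
-f'(s)\le(n-1)\coth\big(\tfrac n2(s-s_0)\big)\qquad\text{for all }s>s_0.
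\end{equation}
\end{lemma}

\begin{proof}
Put $H=-f'$. By Cauchy--Schwarz, $\abs{\phi'}^2\ge H^2/(n-1)$, and thus
\eqref{Sdef} gives
\[
2H'+\tfrac{n}{n-1}H^2\le n(n-1).
\]
For each $s_1>s_0$, the function $(n-1)\coth(\frac n2(s-s_1))$ solves the
corresponding equation and tends to $+\infty$ as $s\searrow s_1$. Hence it
bounds $H$ from above on $(s_1,\infty)$. Let $s_1\searrow s_0$.
\end{proof}

\begin{cor}\label{line}
If in addition $f(s)+(n-1)s\to0$ as $s\to\infty$, then
\[
\int_{s_0}^je^{-f}ds-\frac{e^{(n-1)j}}{n-1}\ge-3e^{(n-1)s_0}
\qquad\text{for all }j>s_0.
\]
\end{cor}

\begin{proof}
Integrating \eqref{grad} from $s$ to infinity, we find
\[
e^{-f(s)}\ge e^{(n-1)s}\big(1-e^{-n(s-s_0)}\big)^{2(n-1)/n}
\ge e^{(n-1)s}\big(1-2e^{-n(s-s_0)}\big).
\]
The integral of $2e^{(n-1)s-n(s-s_0)}$ over $(s_0,\infty)$ equals
$2e^{(n-1)s_0}$, and the claim follows.
\end{proof}

\section{Exchanging a dimension for a component of the map}

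This section is devoted to the proof of the following result.

\begin{prop}\label{step}
Let $(M^m,g,\phi,x,U)$ be a configuration with $2\le m\le7$. Then there exist a
configuration $(M',g',\phi',x',U')$ of dimension $m-1$ and an isometric
immersion $\iota:M'\to M$ such that $U'=\iota^{-1}(U)$ and
\[
\sV(U')\le\sV(U).
\]
The immersion maps $E'_\pm$ into $E_\pm$ and preserves the coordinate $r$.
\end{prop}

Choose an infinite cyclic Riemannian covering $\RR\times T'\to T$, where $T'$ is
a flat torus of dimension $m-2$. A generator of the deck group increases the
coordinate $y\in\RR$ by some $\ell>0$, and $\abs T=\ell\abs{T'}$. Let
$\hat M\to M$ be the pull-back of this covering under $x$, and let
$(y,x'):\hat M\to\RR\times T'$ be the lift of $x$. The form $dy$ descends to
$M$. We use the same letters for objects on $M$ and for their lifts. The sets
$\{r<j\}$ and $\{r\le j\}$ are understood to include everything outside the two
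ends.

Perimeters $P$ and total variations are always taken with the weight $e^{-f}$.
They are the ordinary ones of the conformal metric $e^{-2f/(m-1)}g$. We use the
following standard facts, see \cite{BDG,Giusti,Simon}.
\begin{itemize}
\item[(a)] $L^1_{loc}$-limits of functions of least gradient have least
gradient, and all sublevel sets of such a function minimize perimeter.
\item[(b)] A minimizing set and its complement satisfy uniform lower volume
density bounds at boundary points. In dimension at most seven, the boundary is a
smooth embedded hypersurface.
\item[(c)] If minimizing sets for smoothly convergent metrics converge in
$L^1_{loc}$ to a set with smooth boundary, then the boundaries converge locally
smoothly with multiplicity one.
\end{itemize}

\subsection{A circle-valued map of least gradient}

We first construct barriers. For a large number $r_1$, define
$\theta(r)\in(0,\frac\pi2]$ and $b(r)$ on $[r_1,\infty)$ by
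\[
\sin\theta(r)=e^{-n(r-r_1)/2},\qquad b(r)=\int_r^\infty e^{-s}\tan\theta(s)\,ds.
\]
The function $b$ is absolutely continuous on $[r_1,\infty)$, and
$e^rb=O(e^{-nr/2})$. In each end of $\hat M$, the hypersurfaces
$\{y=t+b(r)\}$, $t\in\RR$, foliate $\{r>r_1\}$ and become tangent to
$\{r=r_1\}$. For the model pair, their unit normal is
$e^{-r}\cos\theta\,\partial_y+\sin\theta\,\partial_r$. Their principal
curvatures are bounded by $n$, and their weighted mean curvature is
\[
(\sin\theta)'+(n-1)\sin\theta=\big(\tfrac n2-1\big)\sin\theta.
\]
Let $Z$ be the unit normal with respect to $g$. By \eqref{tor}, its weighted
divergence $\dv_\mu Z=\dv Z-Z(f)$ is bounded and satisfies
\begin{equation}\label{divZ}
\dv_\mu Z\ge\big(\tfrac n2-1\big)e^{-n(r-r_1)/2}-Ce^{-\delta r}>0
\qquad\text{on }\{r>r_1\},
\end{equation}
provided that $r_1$ is large. We fix such an $r_1$.

\begin{lemma}\label{least}
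There is a bounded function $w\in BV_{loc}(M)$ with $\abs w\le b(r)$ on
$\{r>r_1\}$ such that $\psi=y+w$ has least gradient in every ball of $\hat M$
which projects injectively to $M$.
\end{lemma}

\begin{proof}
For $j>r_1$, minimize $\int_{\{r\le j\}}\abs{dy+Dw}\,d\mu$ among all
$w\in BV(M)$ which vanish on $\{r>j\}$. A minimizer $w_j$ exists by the direct
method. Put $\psi_j=y+w_j$. By the coarea formula, the functional equals
$\int_0^\ell P(F_t;\{r\le j\})\,dt$, where $F_t=\{\psi_j<t\}\subset\hat M$.

Let $D_t=\hat M\setminus\{r\ge r_1,\ y\ge t+b(r)\}$. The continuous field $Z$ is
the outward unit normal along all of $\partial D_t$, including the part which
lies in $\{r=r_1\}$. For almost every $t$, the set $F_t\setminus D_t$ has finite
volume and perimeter and lies in $\{r\le j\}$. The divergence theorem on this
set yields
\[
P(F_t\cap D_t;\{r\le j\})\le P(F_t;\{r\le j\})
-\int_{F_t\setminus D_t}\dv_\mu Z\,d\mu.
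\]
The sets $F_t\cap D_t$ are the sublevel sets of the competitor obtained by
replacing $w_j$ with $\max(w_j,-b)$ on $\{r>r_1\}$. Minimality and \eqref{divZ}
therefore imply $w_j\ge-b$ there. Reversing the sign of $y$, we also get
$w_j\le b$.

For fixed $i>r_1$ and $j>i$, compare $w_j$ with the function which equals $w_j$
on $\{r>i\}$ and zero elsewhere. This bounds the variation of $w_j$ on
$\{r<i\}$ independently of $j$. Every component of $M$ contains an end, where
$\abs{w_j}\le b$. So the Poincar\'e inequality gives local $L^1$ bounds, and a
subsequence converges in $L^1_{loc}$ to a function $w$. By (a), $\psi=y+w$ has
the stated minimizing property.

Finally, if $\{\psi\ge t\}$ meets a small ball in a set of positive measure,
then by (b) it fills a definite fraction of the concentric ball of twice the
radius. Thus $t$ is bounded above in terms of the local $L^1$ norm of $\psi$.
The same applies to $-\psi$. Hence $w$ is locally bounded, and so it is bounded.
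\end{proof}

\begin{rem}
A function $\psi$ is harmonic for the metric $g+\alpha\D\psi\otimes\D\psi$
exactly if it is a critical point of the volume of this metric. After division
by $\sqrt\alpha$, this volume tends to the total variation as $\alpha\to\infty$.
In this sense, Lemma \ref{least} describes a strong coupling limit. The
observation is not used below.
\end{rem}

\subsection{Asymptotics of the level sets}

Let $\Omega_t=\{\psi<t\}$, and let $\Sigma_t$ be the support of its perimeter
measure. By (a) and (b), each $\Sigma_t$ is a smooth, properly embedded,
two-sided hypersurface of $\hat M$ with vanishing weighted mean curvature. Since
$w$ is bounded, $\Sigma_t\cap\{r\le j\}$ is compact for every $j$. We denote by
$\nu$ the unit normal pointing out of $\Omega_t$.

\begin{lemma}\label{graph}
There is a number $r_2$ such that, in each end, $\Sigma_t\cap\{r\ge r_2\}$ is a
graph $\{y=y_t(r,x')\}$ with
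\begin{equation}\label{yt}
e^r(y_t-t)=O_\infty(e^{-nr/2})
\end{equation}
uniformly in $t$. Moreover, for $t<t'\le t+1$ the difference quotient
$z=(y_{t'}-y_t)/(t'-t)$ satisfies
\begin{equation}\label{zbound}
1-e^{-\delta(r-r_2)}\le z\le1+Ke^{-\delta(r-r_2)},\qquad
K=\max\Big\{1,\max_{r=r_2}z\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
On $\{r>r_1\}$ we have $\{y<t-b\}\subset\Omega_t\subset\{y<t+b\}$ up to null
sets. Thus $\Sigma_t$ stays within distance $Ce^{-nr/2}$ of $\{y=t\}$. Consider
hyperbolic balls of radius two centered on $\{y=t\}$ at heights $r\to\infty$.
They eventually project injectively to $M$. After an isometry of the model and
multiplication of the weight by a constant, the metric and the weight converge
smoothly to those of the model, and $\Omega_t$ converges to a half-space. By
(c), $\Sigma_t$ is a graph for large $r$, and $e^r(y_t-t)$ tends to zero with
all derivatives, uniformly in $t$. The weighted mean curvature of $\{y=t\}$ is
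$O_\infty(e^{-\delta r})$, so the Schauder estimates give \eqref{yt}.

For the model pair, the graph of a function $Y(r,x')$ has weighted mean
curvature
\[
-e^r\bigg(e^{-nr}\partial_r\Big(\frac{e^{nr}\partial_rY}{Q}\Big)
+e^{-2r}\dv_{T'}\frac{\D^{T'}Y}{Q}\bigg),\qquad
Q^2=1+e^{2r}(\partial_rY)^2+\abs{\D^{T'}Y}^2.
\]
For the pair $(g,\phi)$ there is an additional term. It is a smooth function of
the point and of the first two derivatives of $Y$ multiplied by $e^r$, and it is
$O_\infty(e^{-\delta r})$ where these are bounded. Recall that $\partial_y$ has
hyperbolic length $e^r$. Subtracting the equations for $y_t$ and $y_{t'}$ and
dividing by $e^r(t'-t)$, we obtain a linear equation
\begin{equation}\label{Lz}
\sL z:=\partial_r^2z+n\,\partial_rz+e^{-2r}\Lap_{T'}z+\mathcal Ez=0.
\end{equation}
Here $\mathcal E$ is an operator of order at most two whose coefficients are
$O_\infty(e^{-\delta r})$, uniformly in $t$ and $t'$. Indeed, by \eqref{yt} the
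nonlinearity of the model only contributes $O_\infty(e^{-nr})$.

Put $\zeta=e^{-\delta(r-r_2)}$ and $c_0=\frac12\delta(n-\delta)>0$. If $r_2$ is
large, then
\[
\sL\zeta\le-c_0\zeta,\qquad\abs{\sL1}\le c_0\zeta\qquad\text{on }\{r\ge r_2\}.
\]
So $1-\zeta$ is a subsolution, and $1+K\zeta$ is a supersolution whenever
$K\ge1$. The supersolution $1+\zeta$ is bounded away from zero, and hence $\sL$
obeys the maximum principle for functions tending to zero at infinity. We have
$z\ge0$ because $\Omega_t\subset\Omega_{t'}$, and $z\to1$ at infinity by
\eqref{yt}. This proves \eqref{zbound}.
\end{proof}

\subsection{The new component of the map}

For integers $j>r_2$ and $t\in[0,\ell]$, we define the non-decreasing functions
\[
V_j(t)=\mu\big(\{0\le\psi<t\}\cap U_j\big),\qquad
\bar V_j(t)=\mu\big(\{0\le\psi<t\}\cap\{r<j\}\big),
\]
where the sets are taken in $\hat M$. Since $\{0\le\psi<\ell\}$ is a fundamental
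domain for the deck group, $V_j(\ell)$ is the measure of $U_j$ in $M$. In
particular,
\begin{equation}\label{mono}
\int_0^\ell V_j'(t)\,dt\le\mu(U_j).
\end{equation}
Call $t\in(0,\ell)$ \emph{good} if all $V_j$ and $\bar V_j$ are differentiable
at $t$. Almost every $t$ is good.

\begin{lemma}\label{jacobi}
If $t$ is good, there is a smooth function $u\ge0$ on $\Sigma=\Sigma_t$ with
\begin{equation}\label{jac}
\Lap_\Sigma u-\scal{\D^\Sigma f,\D^\Sigma u}
+\big(\abs A^2+(\Rc+\Hess f)(\nu,\nu)\big)u=0,
\end{equation}
where $A$ is the second fundamental form, and
\begin{equation}\label{sweep}
\int_{\Sigma\cap U_j}ue^{-f}dA\le V_j'(t)\qquad\text{for all }j.
\end{equation}
On both ends we have $u=e^r(1+O_\infty(e^{-\delta r}))$. Moreover,
$u\ge e^r(1-Ce^{-\delta r})$ on $\{r\ge r_2\}$ with $C$ independent of $t$.
\end{lemma}

\begin{proof}
The functions $\bar V_j$ are continuous at $t$, so $\Omega_{t'}\to\Omega_t$ in
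$L^1_{loc}$ as $t'\searrow t$. By (c), over any compact part of $\Sigma$ the
hypersurface $\Sigma_{t'}$ is eventually the normal graph of a function
$\eta_{t'}\ge0$ which tends to zero smoothly. Up to a null set, the region
between the two hypersurfaces lies in $\{t\le\psi<t'\}$. Hence the quotients
$\eta_{t'}/(t'-t)$ are bounded in $L^1_{loc}$, in terms of the numbers
$\bar V_j'(t)$. They solve linear elliptic equations whose coefficients converge
to those of the Jacobi equation \eqref{jac}. By the Harnack inequality and the
Schauder estimates, a subsequence converges locally smoothly to a solution
$u\ge0$.

Over a compact subset of $\Sigma\cap U_j$, the region between the hypersurfaces
is eventually contained in the open set $U_j$. Dividing its measure by $t'-t$
and exhausting $\Sigma\cap U_j$, we obtain \eqref{sweep}.

On the ends, the difference quotients of Lemma \ref{graph} converge along the
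same subsequence to a function $z$ with $u=z\,g(\partial_y,\nu)$. In particular,
the constants $K$ stay bounded, and the limit satisfies \eqref{zbound} and an
equation of the form \eqref{Lz}. The Schauder estimates give
$z=1+O_\infty(e^{-\delta r})$. By \eqref{tor} and \eqref{yt}, we have
$g(\partial_y,\nu)=e^r(1+O_\infty(e^{-\delta r}))$ uniformly in $t$. Both
asymptotic statements follow, the second from the lower bound in \eqref{zbound},
which does not involve $K$.
\end{proof}

\subsection{Choice of the level}

\begin{proof}[Proof of Proposition \ref{step}]
For good $t$, set
\[
G_j(t)=\frac{V_j'(t)}{\abs{T'}}-\frac{e^{(n-1)j}}{n-1}.
\]
By Lemmas \ref{graph} and \ref{jacobi}, on the part of $\Sigma_t$ over
$E_+\cap\{r\ge r_2\}$ we have
\[
ue^{-f}dA\ge e^{(n-1)r}(1-Ce^{-\delta r})\,dr\,dV_{T'}.
\]
As $\delta>n-1$, inequality \eqref{sweep} shows that $G_j(t)\ge-C$ with $C$
independent of $t$ and $j$. Fatou's lemma, \eqref{mono} and
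$\abs T=\ell\abs{T'}$ now yield
\[
\frac1\ell\int_0^\ell\liminf_{j\to\infty}G_j(t)\,dt\le\sV(U).
\]
We can therefore fix a good $t$ with $\liminf_jG_j(t)\le\sV(U)$.

Let $M'$ be the union of the noncompact components of $\Sigma_t$, let $g'$ be
the induced metric and let $\iota$ be the projection to $M$. By Lemma
\ref{graph}, $M'$ has exactly two ends. The function $u$ is positive far out in
these ends, and hence on all of $M'$ by the strong maximum principle. Define
\[
\phi'=(\phi\circ\iota,\log u):M'\to\RR^{n-m+1},\qquad U'=\iota^{-1}(U).
\]
In the coordinates $(r,x')$, we have
\[
g'=dr^2+e^{2r}g_{T'}+e^{2r}dy_t\otimes dy_t+O_\infty(e^{-\delta r}),
\]
and the third term is $O_\infty(e^{-nr})$ by \eqref{yt}. Together with Lemma
\ref{jacobi}, this shows that both ends are toroidal for $(g',\phi')$. The map
$x'$ is the projection on them. Identity \eqref{Sid} from the appendix gives
$S(g',\phi')\ge S(g,\phi)\circ\iota$. So we have constructed a configuration.
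Its measure is $d\mu'=ue^{-f}dA$, and \eqref{sweep} implies
$\sV(U')\le\liminf_jG_j(t)\le\sV(U)$.
\end{proof}

\section{The volume inequality for toroidal ends}

We now combine the two preceding sections. Apart from completeness, nothing is
assumed about the other ends of the manifold.

\begin{thm}\label{torus}
Let $1\le m\le\min\{n,7\}$, and let $(g,\phi)$ be a pair on a manifold $M^m$
without boundary, with $g$ complete and $S(g,\phi)\ge-n(n-1)$. Suppose that $E$
is a toroidal end whose projection to $T$ extends to a smooth map $M\to T$. Then
$\sV(M)\ge0$.
\end{thm}

\begin{proof}
For $L>0$, let $U$ be the open $L$-neighbourhood of $E$. By completeness, there
is a smooth domain which contains $\bar U$ in its interior and is the union of
$E$ and a compact set. Let $\tilde M$ be its double, with closed components
removed. On $\tilde M$, choose a smooth pair which agrees with $(g,\phi)$ on $U$
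and on its mirror image. The map to $T$ extends by reflection and can be
smoothed away from the ends. This gives a configuration with $E_+=E$ and
$\sV(U)\le\sV(M)$.

Apply Proposition \ref{step} $m-1$ times. The result is a one-dimensional
configuration with renormalized volume at most $\sV(U)$. It has two ends and no
closed component, so it is a line. It comes with a unit speed immersion
$\gamma:\RR\to\tilde M$ running from $E_-$ to $E_+$. By \eqref{tor}, we can
normalize the arclength so that
\begin{equation}\label{arc}
s=r(\gamma(s))+O(e^{-\delta s})\qquad\text{as }s\to\infty.
\end{equation}

Let $s_*$ be the last time at which $\gamma$ meets $\partial E$. Since
$\abs{\D r}\le1+Ce^{-\delta r}$ on $E$, we have $s-s_*\ge r(\gamma(s))-C_0$ for
$s>s_*$, where $C_0$ depends only on the metric of $E$. Letting $s\to\infty$
gives $s_*\le C_0$. Consequently, $\gamma(s)\in U$ for all $s>s_0:=C_0-L$.

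On $(s_0,\infty)$, the one-dimensional pair thus satisfies the hypotheses of
Corollary \ref{line}. By \eqref{arc} and $\delta>n-1$, it makes no difference in
\eqref{Vdef} whether we cut off with $s$ or with $r$. We conclude that
\[
\sV(M)\ge\sV(U)\ge-3e^{(n-1)(C_0-L)}.
\]
The theorem follows as $L\to\infty$.
\end{proof}

The model shows that the inequality is sharp for every $m$.

\section{The volume-renormalized mass}

From now on, $3\le n\le7$. We prove a lower bound which tolerates small
violations of the curvature condition. This flexibility is used both to remove
the asymptotic tail of the metric and to study the case of equality.

\subsection{Metrics which are hyperbolic near infinity}

\begin{lemma}\label{compact}
Let $(M,g)$ be asymptotically hyperbolic with $g=h$ outside a compact set.
Suppose that $R+n(n-1)\ge q$ for a smooth, compactly supported function $q$ with
$\abs q\le1$. Then
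\begin{equation}\label{quant}
\mVR(g)\ge\int_Mq\,dV-C(n)\int_Mq^2\,dV.
\end{equation}
\end{lemma}

\begin{proof}
Choose $j$ so large that $g=h$ and $q=0$ outside $M_{j-1}$. Write $\HH^n$ as
$\RR\times\RR^{n-1}$ with the metric $dr^2+e^{2r}dx^2$, and take a lattice in
$\RR^{n-1}$ for which $\bar B_j$ embeds into the quotient $\RR\times T$.
Replacing this ball by $\bar M_j$, we get a complete manifold $(X,\bar g)$ with a
toroidal end and a cusp of finite volume. Near $\partial B_j$ the projection to
$T$ lifts to $\RR^{n-1}$, so it extends over $X$. By construction,
\begin{equation}\label{VX}
2(n-1)\abs T\,\sV(X,\bar g)=\mVR(g).
\end{equation}

Put $c=\frac{4(n-1)}{n-2}>4$ and $p=\frac{n+2}{n-2}$. We solve the linear
equation
\begin{equation}\label{veq}
-\Lap v+nv+c^{-1}q\,(1+v)=0
\end{equation}
on $X$ by exhaustion with zero boundary values. Since $n+q/c\ge n-\frac14$, the
maximum principle and the energy estimate give
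\begin{equation}\label{vest}
\abs v\le\tfrac12,\qquad
\int_X\big(\abs{\D v}^2+v^2\big)dV\le C(n)\int_Xq^2\,dV.
\end{equation}
For large $r$ we have
$(-\Lap+n)e^{-\delta r}=(n-\delta)(1+\delta)e^{-\delta r}>0$. Using this barrier
and the Schauder estimates, we obtain $v=O_\infty(e^{-\delta r})$ on the
toroidal end. The cusp has finite volume, and thus $v$, $\abs{\D v}$ and
$\Lap v$ are integrable over $X$. Hence $\int\Lap v\,dV=0$, that is,
\begin{equation}\label{vint}
n\int_Xv\,dV=-\frac1c\int_Xq\,(1+v)\,dV.
\end{equation}

The metric $\tilde g=(1+v)^{4/(n-2)}\bar g$ is complete and has a toroidal end.
By \eqref{veq} and the identity $cn=n(n-1)(p-1)$, its scalar curvature satisfies
\begin{align*}
\tilde R\,(1+v)^p&=-c\Lap v+\bar R\,(1+v)\ge-cnv-n(n-1)(1+v)\\
&=-n(n-1)(1+pv)\ge-n(n-1)(1+v)^p.
\end{align*}
Theorem \ref{torus} with $m=n$ therefore applies to $\tilde g$. With
\eqref{vest} and \eqref{vint}, it yields
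\begin{align*}
0\le\abs T\,\sV(X,\tilde g)
&=\abs T\,\sV(X,\bar g)+\int_X\big((1+v)^{\frac{2n}{n-2}}-1\big)dV\\
&\le\abs T\,\sV(X,\bar g)-\frac1{2(n-1)}\int_Xq\,dV+C(n)\int_Xq^2\,dV.
\end{align*}
In view of \eqref{VX}, this is the claim.
\end{proof}

\subsection{General asymptotics}

Let $m(j;g)$ denote the expression under the limit in \eqref{mass}. Linearizing
the scalar curvature at $h$ and using \eqref{decay}, we have
\[
\big(R+n(n-1)\big)dV_g=\dv_h(\dv_hk-d\tr_hk)\,dV_h+2(n-1)(dV_g-dV_h)
+O(e^{-2\beta\rho})\,dV_h.
\]
Integration gives, for large $j<j'$,
\begin{equation}\label{annulus}
m(j';g)-m(j;g)=\int_{M_{j'}\setminus M_j}\big(R+n(n-1)\big)dV_g
+O\big(e^{(n-1-2\beta)j}\big).
\end{equation}
This is the reason why the limit \eqref{mass} exists.

\begin{prop}\label{general}
Let $(M,g)$ be asymptotically hyperbolic with $R+n(n-1)$ integrable. Suppose
that $R+n(n-1)\ge q$, where $q$ is smooth and compactly supported with
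$\abs q\le1$. Then \eqref{quant} holds.
\end{prop}

\begin{proof}
Fix a smooth function $\chi:\RR\to[0,1]$ which equals $0$ on $(-\infty,0]$ and
$1$ on $[1,\infty)$. For large $j$, define
\[
g_j=g-\chi(\rho-j-1)\,k,\qquad q_j=q+\chi(\rho-j)\big(R_{g_j}+n(n-1)\big).
\]
Then $g_j=g$ on $M_{j+1}$ and $g_j=h$ outside $M_{j+2}$. The metrics $g_j$
satisfy \eqref{decay} uniformly. Since $R_g+n(n-1)\ge0$ outside the support of
$q$, we have $R_{g_j}+n(n-1)\ge q_j$.

The difference $q_j-q$ is supported in $\{j\le\rho\le j+2\}$ and is of size
$O(e^{-\beta j})$. Hence $\abs{q_j}\le1$ for large $j$. As $2\beta>n-1$, we also
have $\int q_j^2\,dV_{g_j}\to\int q^2\,dV_g$. Next, apply \eqref{annulus} to
$g_j$ between the radii $j$ and $j+3$. The integral of $R_g+n(n-1)$ over
$M_{j+1}\setminus M_j$ tends to zero, and so
\[
\mVR(g_j)=m(j+3;g_j)=\mVR(g)+\int_M(q_j-q)\,dV_{g_j}+o(1).
\]
Insert this into Lemma \ref{compact} for $(g_j,q_j)$. The integrals of $q_j-q$
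cancel, and \eqref{quant} follows as $j\to\infty$.
\end{proof}

\subsection{Positivity and the case of equality}

\begin{thm}\label{main}
Let $(M^n,g)$ be asymptotically hyperbolic with $3\le n\le7$, and suppose that
$R+n(n-1)$ is nonnegative and integrable. Then $\mVR(g)\ge0$. If $\mVR(g)=0$,
then $\Rc=-(n-1)g$.
\end{thm}

\begin{proof}
The inequality is Proposition \ref{general} with $q=0$.

Assume that $\mVR(g)=0$. Take $q=t\eta\,(R+n(n-1))$ with a compactly supported
cut-off function $0\le\eta\le1$ and a small $t>0$. Then \eqref{quant} gives
$\int\eta\,(R+n(n-1))\,dV\le O(t)$. Hence $R\equiv-n(n-1)$.

Now let $\sigma$ be a compactly supported symmetric two-tensor. For small
$\abs t$, put $g_t=g+t\sigma$ and $q_t=R_{g_t}+n(n-1)$. The function $q_t$ has
compact support and is $O(t)$. Moreover,
\[
\mVR(g_t)=(n-1)t\int_M\tr_g\sigma\,dV+O(t^2),\qquad
\int_Mq_t\,dV_{g_t}=-t\int_M\scal{\Rc,\sigma}\,dV+O(t^2).
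\]
Proposition \ref{general} applied to $(g_t,q_t)$ yields
\[
t\int_M\scal{\Rc+(n-1)g,\sigma}\,dV\ge-Ct^2
\]
for both signs of $t$. The integral therefore vanishes for every $\sigma$.
\end{proof}

\begin{cor}
If, in the situation of Theorem \ref{main}, the decay \eqref{decay} holds with
some $\beta>n-1$, then
$\lim_{j\to\infty}\big(\vol_g(M_j)-\vol_h(B_j)\big)\ge0$.
\end{cor}

\begin{proof}
The boundary integral in \eqref{mass} is $O(e^{(n-1-\beta)j})$.
\end{proof}

\begin{rem}
By a theorem of Qing \cite{Qing}, a smoothly conformally compact Einstein
manifold of dimension at most seven whose conformal infinity is the round sphere
is hyperbolic space. Among smoothly conformally compact metrics, equality in
Theorem \ref{main} thus holds only for $\HH^n$.
\end{rem}

\appendix
\section{The scalar curvature of the reduced pair}

Let $(g,\phi)$ be a pair on $M$, and let $\Sigma$ be a hypersurface with unit
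normal $\nu$ and mean curvature $H=\dv_\Sigma\nu=\nu(f)$. Let $u>0$ solve
\eqref{jac}. We claim that
\begin{equation}\label{Sid}
S\big(g|_\Sigma,(\phi,\log u)\big)=S(g,\phi)+\abs A^2+\abs{\nu(\phi)}^2.
\end{equation}
This is the weighted form of the Schoen--Yau rearrangement \cite{SY,GL}. It
plays the role which the evolution equation for $R-\alpha\abs{\D\phi}^2$ plays
in \cite{Muller}.

To verify it, we use
\begin{align*}
R_\Sigma&=R-2\Rc(\nu,\nu)+H^2-\abs A^2,&
\Lap_\Sigma f&=\Lap f-H^2-\Hess f(\nu,\nu),\\
\abs{\D^\Sigma\phi}^2&=\abs{\D\phi}^2-\abs{\nu(\phi)}^2,&
\abs{\D^\Sigma f}^2&=\abs{\D f}^2-H^2.
\end{align*}
The terms $H^2$ cancel, and we obtain
\[
R_\Sigma-\abs{\D^\Sigma\phi}^2+2\Lap_\Sigma f-\abs{\D^\Sigma f}^2
=S(g,\phi)-2(\Rc+\Hess f)(\nu,\nu)-\abs A^2+\abs{\nu(\phi)}^2.
\]
Appending $\log u$ to $\phi$ replaces $f$ by $f-\log u$. This changes the left
hand side by
\[
-2\Lap_\Sigma\log u+2\scal{\D^\Sigma f,\D^\Sigma\log u}-2\abs{\D^\Sigma\log u}^2
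=-\frac2u\big(\Lap_\Sigma u-\scal{\D^\Sigma f,\D^\Sigma u}\big).
\]
By \eqref{jac}, the last expression equals $2\abs A^2+2(\Rc+\Hess f)(\nu,\nu)$,
and \eqref{Sid} follows.

\begin{thebibliography}{99}
\bibitem{ACG} L.~Andersson, M.~Cai and G.~Galloway, \emph{Rigidity and
positivity of mass for asymptotically hyperbolic manifolds}, Ann. Henri
Poincar\'e 9 (2008).
\bibitem{BDG} E.~Bombieri, E.~De Giorgi and E.~Giusti, \emph{Minimal cones and
the Bernstein problem}, Invent. Math. 7 (1969).
\bibitem{BC} S.~Brendle and O.~Chodosh, \emph{A volume comparison theorem for
asymptotically hyperbolic manifolds}, Comm. Math. Phys. 332 (2014).
\bibitem{BH} S.~Brendle and P.-K.~Hung, \emph{Systolic inequalities and the
Horowitz--Myers conjecture}, preprint (2024).
\bibitem{CH} P.~Chru\'sciel and M.~Herzlich, \emph{The mass of asymptotically
hyperbolic Riemannian manifolds}, Pacific J. Math. 212 (2003).
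\bibitem{DKM} M.~Dahl, K.~Kr\"oncke and S.~McCormick, \emph{A
volume-renormalized mass for asymptotically hyperbolic manifolds},
arXiv:2307.06196.
\bibitem{FCS} D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete
stable minimal surfaces in 3-manifolds of nonnegative scalar curvature}, Comm.
Pure Appl. Math. 33 (1980).
\bibitem{Giusti} E.~Giusti, \emph{Minimal surfaces and functions of bounded
variation}, Birkh\"auser, 1984.
\bibitem{GL} M.~Gromov and H.~B.~Lawson, \emph{Positive scalar curvature and the
Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).
\bibitem{HM} G.~Horowitz and R.~Myers, \emph{The AdS/CFT correspondence and a
new positive energy conjecture for general relativity}, Phys. Rev. D 59 (1998).
\bibitem{HJS} X.~Hu, D.~Ji and Y.~Shi, \emph{Volume comparison of conformally
compact manifolds with scalar curvature $R\ge-n(n-1)$}, Ann. Henri Poincar\'e 17
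(2016).
\bibitem{JKY} R.~Jouttij\"arvi, K.~Kr\"oncke and L.~Yudowitz, \emph{Static
vacuum spacetimes with $\Lambda<0$ as attractors of the Ricci-harmonic flow},
arXiv:2604.22585.
\bibitem{Knothe} H.~Knothe, \emph{Contributions to the theory of convex bodies},
Michigan Math. J. 4 (1957).
\bibitem{KOP} K.~Kr\"oncke, F.~Oronzio and A.~Pinoy, \emph{Green functions and a
positive mass theorem for asymptotically hyperbolic 3-manifolds}, preprint
(2025).
\bibitem{List} B.~List, \emph{Evolution of an extended Ricci flow system}, Comm.
Anal. Geom. 16 (2008).
\bibitem{Muller} R.~M\"uller, \emph{Ricci flow coupled with harmonic map flow},
Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem{Qing} J.~Qing, \emph{On the rigidity for conformally compact Einstein
manifolds}, Int. Math. Res. Not. (2003).
\bibitem{Schoen} R.~Schoen, \emph{Variational theory for the total scalar
curvature functional for Riemannian metrics and related topics}, Lecture Notes
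in Math. 1365, Springer, 1989.
\bibitem{SY} R.~Schoen and S.-T.~Yau, \emph{On the structure of manifolds with
positive scalar curvature}, Manuscripta Math. 28 (1979).
\bibitem{Simon} L.~Simon, \emph{Lectures on geometric measure theory},
Australian National University, 1983.
\bibitem{Stern} D.~Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J.
Differential Geom. 122 (2022).
\bibitem{Wang} X.~Wang, \emph{The mass of asymptotically hyperbolic manifolds},
J. Differential Geom. 57 (2001).
\end{thebibliography}
\end{document}
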